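\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{cor}{Corollary}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{The isomorphism problem for expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify $C^2$ expanding maps of closed manifolds, in every dimension, up to measure-theoretic isomorphism. Each is isomorphic to the product of a uniform one-sided Bernoulli shift and a canonical smooth factor, its core. The degree and the smooth conjugacy class of the core are complete invariants. The H\"older scale below $C^2$ admits no such classification: for every $\alpha<1$, the isomorphism problem for arbitrary measure-preserving automorphisms reduces to that for $C^{1+\alpha}$ expanding circle maps. In particular, isomorphism of these circle maps is not a Borel relation.
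\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected Riemannian manifold, and let $f\colon M\to M$ be an expanding map: for some $\lambda\in(0,1)$,
$$\|Df(v)\|\geq\lambda^{-1}\|v\|\quad\text{for all }v\in TM.$$
If $Df$ is H\"older continuous, then $f$ preserves a unique absolutely continuous probability measure $\mu_f$. Two such maps $f,g$ are {\it isomorphic} if there is a measure-preserving bijection $h$ between sets of full measure with $h\circ f=g\circ h$. We ask when this happens.

The natural extensions of these systems are Bernoulli, so by Ornstein's theorem entropy classifies them. The maps themselves have further invariants. If $\rho$ is the density of $\mu_f$, then every isomorphism preserves the {\it Jacobian}
$$J_f=|\det Df|\,\frac{\rho\circ f}{\rho}.$$
Shub and Sullivan \cite{SS} proved that an isomorphism between $C^2$ expanding circle maps with nonconstant Jacobian agrees a.e.\ with a diffeomorphism. They also raised the problem of finding complete invariants, which was pursued on the circle by Cowen \cite{C}. To our knowledge, the isomorphism problem has remained open in dimension greater than one, and in smoothness less than $C^2$. We treat both cases.

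\subsection{Statements of the results}
Let $f$ be of class $C^{r+1}$, with $r\in\{1,2,\dots,\infty\}$. Then $J_f$ is $C^r$. A {\it transition} of $f$ is a locally defined continuous map $\tau$ such that $f^i\circ\tau=f^j$ for some $i,j\geq0$. Put
$$E(x)=\bigcap_\tau\ker d_x(J_f\circ\tau),$$
where $\tau$ ranges over the transitions defined near $x$. We show in Section 2 that $E$ is tangent to an $f$-invariant foliation with compact leaves. Let $\pi_f\colon M\to\bar M$ be the projection to the space of leaves, which is the quotient of a closed manifold by a finite group. We call the induced map $\bar f\colon\bar M\to\bar M$ the {\it core} of $f$, and put $\bar\mu_f=(\pi_f)_*\mu_f$.

Let $g\colon N\to N$ be a second such map. We say $\bar h\colon\bar M\to\bar N$ is $C^r$ if near every point of $M$ there is a $C^r$ map $H$ into $N$ with $\pi_g\circ H=\bar h\circ\pi_f$. A {\it $C^r$ conjugacy} of the cores is a bijection $\bar h$ such that $\bar h$, $\bar h^{-1}$ are $C^r$ and $\bar h\circ\bar f=\bar g\circ\bar h$. Let $\mathcal B_d$ denote the one-sided Bernoulli shift on $d$ equiprobable symbols.

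\begin{theorema}
Let $f$ and $g$ be $C^{r+1}$ expanding maps of closed connected manifolds, $r\geq1$.
\smallskip

\noindent{\rm (1)} There is an integer $d_f\geq1$ such that $(f,\mu_f)$ is isomorphic to $(\bar f,\bar\mu_f)\times\mathcal B_{d_f}$.

\noindent{\rm (2)} For every isomorphism $h$ from $f$ to $g$ there is a $C^r$ conjugacy $\bar h$ of the cores such that $\pi_g\circ h=\bar h\circ\pi_f$ a.e.

\noindent{\rm (3)} $f$ and $g$ are isomorphic if and only if they have the same number of preimages and their cores are $C^r$ conjugate.
\end{theorema}

The two manifolds need not have the same dimension. The core is a point exactly when $J_f$ is constant. For an intermediate example, let $f_0$ be a circle map with nonconstant Jacobian. Then every skew product $(x,y)\mapsto(f_0(x),2y+\varphi(x))$ has core $f_0$, so all of them are isomorphic. Typically the core is the whole map.

\begin{cor}
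Suppose that $f$ has a periodic point $x=f^nx$ such that no product of a nonempty subfamily of the eigenvalues of $D_xf^n$ is an integer. Then every isomorphism from $f$ to a $C^{r+1}$ expanding map agrees a.e.\ with a $C^r$ diffeomorphism. This condition is open and dense among $C^{r+1}$ expanding maps.
\end{cor}

The closest earlier result is due to Gogolev and Rodriguez Hertz \cite{GRH}. For an open and dense set of expanding maps, they proved that an absolutely continuous conjugating {\it homeomorphism} is smooth. We borrow from them the device of forming a foliation from the common level sets of a family of functions. Theorem A assumes neither continuity of the conjugacy nor genericity. In the conformal analytic setting, measurable rigidity of nonlinear repellers goes back to Sullivan \cite{Su}. The case of constant Jacobian in (1) follows from the criterion of Hoffman and Rudolph \cite{HR}; see \cite{M} for tori, and \cite{BH} for obstructions to the one-sided Bernoulli property.

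We now lower the smoothness. Let $\mathcal E_d^\alpha$ be the set of $C^{1+\alpha}$ expanding circle maps of degree $d$ which preserve Lebesgue measure. It is a Borel subset of the space of $C^1$ maps. Let $\Aut$ be the Polish group of all Lebesgue measure-preserving automorphisms of $[0,1]$.

\begin{theoremb}
For every $\alpha\in(0,1)$ and every sufficiently large $d$, there is a Borel map $T\mapsto f_T$ from $\Aut$ to $\mathcal E_d^\alpha$ such that $f_T$, $f_{T'}$ are isomorphic if and only if $T$, $T'$ are isomorphic.
\end{theoremb}

Foreman, Rudolph and Weiss \cite{FRW} proved that the set of isomorphic pairs of ergodic automorphisms is complete analytic, and so not Borel. Moreover, no Borel assignment of countable structures, taken up to isomorphism, is a complete invariant on $\Aut$ \cite{Hj,FW1}. By Theorem B, {\it both conclusions hold for $\mathcal E_d^\alpha$}. Conjugacy by an isometry is a closed relation, so the measurable rigidity theorem of \cite{SS} also fails in $C^{1+\alpha}$.

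Anti-classification theorems are known for diffeomorphisms \cite{FW2,GK}, but we know of none within a uniformly hyperbolic class. Our proof also shows that isomorphism of one-sided Gibbs measures with H\"older potentials on a full shift is not Borel. In contrast, one-sided finite Markov chains were classified by Ashley, Marcus and Tuncel \cite{AMT}.

The proof of Theorem A has two parts. An isomorphism preserves the values of the Jacobian along transitions. Across the leaves, this confines it to finitely many smooth branches, and we show that a measurable solution of the conjugacy equation cannot jump between branches. Along the leaves all preimages have equal weight, and we label them so that long compositions of inverse branches collapse a leaf to a point.

Theorem B rests on the fact that a nonconstant H\"older function can be locally constant almost everywhere. This lets us build a Jacobian which reveals a prescribed factor and hides an extension of it. We encode $T$ in that extension.

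Section 2 constructs the core. Sections 3 and 4 carry out the two parts of the proof of Theorem A. Section 5 encodes automorphisms by triangular maps of the Cantor set, and Section 6 transfers these to the circle.

\section{Properties of the core}
In Sections 2--4 all expanding maps are $C^{r+1}$. We drop the subscript $f$ when only one map is involved.

\subsection{Standard facts}\label{facts}
The measure $\mu$ is mixing and has a positive $C^r$ density; see \cite{KS} and \cite[Section 3]{GRH}. Every nonempty open set is mapped onto $M$ by some iterate. On a small ball $U$, all inverse branches $\tau$ of $f^n$ are defined, contract by $\lambda^n$, and satisfy
\begin{equation}\label{distortion}
\frac{\mu(\tau A)}{\mu(\tau U)}\geq c_0\frac{\mu(A)}{\mu(U)}\quad\text{for all Borel }A\subset U,
\end{equation}
where $c_0>0$ is independent of $n$ and $\tau$. For bounded Borel $\phi$,
\begin{equation}\label{transfer}
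\int\phi\,d\mu=\int\sum_{x\in f^{-1}y}\frac{\phi(x)}{J(x)}\,d\mu(y).
\end{equation}

Thus $1/J(x)$ is the conditional probability of $x$ given $fx$. An isomorphism $h$ from $f$ to $g$ preserves these conditional probabilities, and images and preimages of null sets under $f$ are null. Hence, for a.e.\ $x$ and all $i,j\geq0$,
\begin{equation}\label{trees}
h(f^{-i}f^jx)=g^{-i}g^j(hx),\quad\text{and}\quad J_g\circ h=J_f\ \text{ on }f^{-i}f^jx.
\end{equation}

\subsection{Compact leaves}\label{leaves}
Germs of transitions are closed under composition and inversion. So $D\tau(E(x))=E(\tau x)$ for every transition $\tau$, including $f$ itself. The set where $\dim E$ is minimal is open, nonempty and $f$-invariant, and is therefore all of $M$. Let $q$ be the codimension of $E$. By compactness, for every large $n$, the transitions with $i,j\leq n$ suffice to define $E$ at every point.

Fix such an $n$. The sets $\bigsqcup_{i,j\leq n}f^{-i}f^jx$ are the fibers of a finite covering of $M$. Take a connected finite regular cover $\hat M\to M$, with deck group $\Gamma$, over which this covering becomes trivial. We obtain $C^{r+1}$ maps $\tau_1,\dots,\tau_K\colon\hat M\to M$ whose values at a lift of $x$ list the fiber over $x$. Put
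$$\Phi_f=(J\circ\tau_1,\dots,J\circ\tau_K)\colon\hat M\to\mathbb R^K.$$
This map is $C^r$, and the kernel of its derivative is the lift of $E$. In particular it has constant rank $q$.

By the rank theorem, $E$ integrates to a $C^r$ foliation, and $\hat M$ is covered by finitely many foliated boxes in each of which $\Phi_f$ separates the plaques. So a leaf in $\hat M$ meets each box in at most one plaque, and the leaves are the connected components of the fibers of $\Phi_f$. They are compact, and their intrinsic diameters are bounded by a constant $D$.

The components of the fibers of a continuous map between compact metric spaces form a Hausdorff quotient. Hence the leaf space $V_f$ of $\hat M$ is Hausdorff. The transversals of the boxes make it a closed connected $C^r$ manifold of dimension $q$, and $\hat M\to V_f$ is a submersion. The group $\Gamma$ acts on $V_f$ by $C^r$ diffeomorphisms, and $\bar M=V_f/\Gamma$ is compact and metrizable.

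Write $M_b=\pi^{-1}(b)$, and let $\dist$ be the intrinsic distance in leaves. The map $f\colon M_b\to M_{\bar fb}$ is a covering. Given $y,y'\in M_{\bar fb}$, lifting a shortest path gives a bijection $x\mapsto x'$ between their preimages in $M_b$ such that
\begin{equation}\label{lift}
\dist(x,x')\leq\lambda\dist(y,y').
\end{equation}

\subsection{Conditional measures}
Let $\mu=\int\mu_b\,d\bar\mu(b)$ be the disintegration along the leaves.

\begin{lemma}\label{degree}
There exist an integer $d=d_f$ and a Borel set $B\subset\bar M$, with $\bar\mu(B)=1$ and $\bar fB\subset B$, such that:
\smallskip

\noindent{\rm (a)} $f\colon M_b\to M_{\bar fb}$ has degree $d$ for every $b\in B$;

\noindent{\rm (b)} for a.e.\ $b$, $\mu_b$ is the law of a uniformly chosen preimage in $M_b$ of a point with law $\mu_{\bar fb}$;

\noindent{\rm (c)} $d=1$ if and only if the leaves are points;

\noindent{\rm (d)} if $f^nx=x$, then $|\det(D_xf^n|E)|=d^n$.
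\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the kernel of the action on $V_f$. Call $b=\Gamma v$ regular if the stabilizer of $v$ is $\Gamma_0$. A diffeomorphism of finite order is linearizable near its fixed points. So the remaining $v$ lie in finitely many submanifolds of positive codimension, and a.e.\ $b$ is regular. Let $B$ be the set of points whose forward orbits consist of regular points. It has full measure and is dense.

For $b=\Gamma v$, let $w(b)$ and $w'(b)$ be the integrals of $1$ and of $|\det(Df|E)|$ over the leaf $v$ of $\hat M$. These are positive continuous functions on $\bar M$. For regular $b$, the leaf $v$ covers $M_b$ with degree $|\Gamma_0|$. So the degree in (a) equals $w'(b)/w(\bar fb)$. A continuous function on a connected space, with integer values on a dense set, is constant. This proves (a).

For bounded Borel $\phi$, let $\bar\phi(b)$ be its integral against the measure described in (b). Since $J$ is constant on leaves, (\ref{transfer}) gives
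$$\int\phi\,d\mu=\int\sum_{b\in\bar f^{-1}c}\frac{d}{J(b)}\,\bar\phi(b)\,d\bar\mu(c)=\int\bar\phi\circ\pi\,d\mu.$$
Uniqueness of disintegrations yields (b).

If $d=1$, then (\ref{lift}) shows that $M_b$ has diameter at most $\lambda^nD$ for all $b\in B$ and all $n$. The converse in (c) is clear.

Apply the coarea formula to $\hat M\to V_f$. The conditional densities form a positive continuous function, which is $\Gamma$-invariant by uniqueness. Hence there is a positive continuous $\rho_E$ on $M$ which is the density of $\mu_b$ with respect to leaf volume for a.e.\ $b$. By (b), $d\rho_E=(\rho_E\circ f)|\det(Df|E)|$ holds a.e., and so everywhere. Multiplying along a periodic orbit gives (d).
\end{proof}

\section{Rigidity of the core}
The aim of this section is the following statement.

\begin{prop}\label{rigid}
If $h$ is an isomorphism from $f$ to $g$, then $\pi_g\circ h=\bar h\circ\pi_f$ a.e.\ for some $C^r$ map $\bar h\colon\bar M\to\bar N$.
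\end{prop}

Section \ref{branches} deduces it from a lemma on measurable solutions of the conjugacy equation. That lemma is proved in Section \ref{prooflem}.

\subsection{Finitely many branches}\label{branches}
\begin{lemma}\label{select}
Let $S$ be a continuous self-map of a compact metric space $Y$, and let $u\colon M\to Y$ be a measurable map with $u\circ f=S\circ u$ a.e. Let $U_0\subset M$ be open and nonempty, and let $\psi_i\colon C_i\to Y$ be finitely many continuous maps on relatively closed subsets of $U_0$. Suppose that for a.e.\ $x\in U_0$ there is $i$ with $x\in C_i$ and $u(x)=\psi_i(x)$. Then, for some $i$, $u=\psi_i$ a.e.\ on a nonempty open subset of $M$ contained in $C_i$.
\end{lemma}

Granting this lemma, we prove the proposition. Put $u=\pi_g\circ h$ and $q=\dim V_g$. If $q=0$ there is nothing to prove. Construct $\Phi_f$ and $\Phi_g$ with the same $n$.

Near each point of $\hat N$, some $q$ coordinates of $\Phi_g$ form a submersion. Taking local sections and using compactness, we find finitely many $C^r$ maps $\kappa_i\colon O_i\to\hat N$ on open sets $O_i\subset\mathbb R^q$, and compact sets $K_i\subset O_i$, such that:
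\smallskip

\noindent(i) every leaf of $\hat N$ meets some $\kappa_i(K_i)$;

\noindent(ii) for $\xi\in O_i$, a fixed list of $q$ coordinates of $\Phi_g(\kappa_i\xi)$ equals $\xi$.
\smallskip

Let $\kappa_i'$ be the projection of $\kappa_i$ to $N$. Fix a small ball $U_0\subset M$ and a continuous lift $x\mapsto\hat x$ on it. By (\ref{trees}), for a.e.\ $x\in U_0$, each coordinate of $\Phi_g$ at a lift of $hx$ is one of the coordinates of $\Phi_f(\hat x)$. Since $\Phi_g$ is constant on leaves, (i) and (ii) give $i$ and a list $P$ of $q$ coordinates such that
$$P\Phi_f(\hat x)\in K_i\quad\text{and}\quad u(x)=\pi_g\kappa_i'(P\Phi_f(\hat x)).$$
There are finitely many pairs $(i,P)$, so Lemma \ref{select} applies with $S=\bar g$. We obtain a nonempty open set $U$ and a $C^r$ map $H\colon U\to N$, locally constant along leaves, such that $u=\pi_g\circ H$ a.e.\ on $U$.

Near any point of $M$ there is an inverse branch $\tau$ of some $f^k$ with image in $U$. On its domain,
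$$u=\pi_g\circ g^k\circ H\circ\tau\quad\text{a.e.}$$
These local continuous versions agree on overlaps, because $\mu$ has full support. Together they define a version of $u$ which is constant on leaves and has local $C^r$ lifts. This proves Proposition \ref{rigid}. \qed

\subsection{Proof of Lemma \ref{select}}\label{prooflem}
Let $Z\subset M\times Y$ be the support of the image of $\mu$ under $x\mapsto(x,u(x))$. Let $Z(x)\neq\emptyset$ be its fiber over $x$. We claim that
\begin{equation}\label{onto}
S(Z(x))=Z(fx)\quad\text{for every }x\in M.
\end{equation}
The inclusion $\subset$ holds because $f\times S$ preserves the measure. Conversely, let $y'\in Z(fx)$. Choose points $x_k'\to fx$ with $u(x_k')\to y'$, outside a suitable null set. Then their preimages $x_k\to x$ satisfy $(x_k,u(x_k))\in Z$ and $Su(x_k)=u(x_k')$. Any accumulation point of $u(x_k)$ lies in $Z(x)$ and is mapped to $y'$.

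Over $U_0$, the set $Z$ lies in the union of the graphs of the $\psi_i$. The finitely many sets $\{x\in C_i\colon\psi_i(x)\in Z(x)\}$ and $\{x\in C_i\cap C_j\colon\psi_i(x)=\psi_j(x)\}$ are closed in $U_0$. Choose a small ball $U\subset U_0$ which avoids their boundaries. After renumbering,
$$Z(x)=\{\psi_1(x),\dots,\psi_k(x)\}\quad\text{for all }x\in U,$$
and these $k$ points are distinct. Each graph over $U$ is open in $Z$. So each set $A_i=\{x\in U\colon u(x)=\psi_i(x)\}$ has positive measure. It remains to show that $k=1$. We use a density argument along inverse branches, as in the regularity theory of cohomological equations \cite{G,Ta}.

Let $\tau$ be an inverse branch of $f^n$ on $U$ with $\tau U\subset U$. By (\ref{onto}), $S^n$ maps $Z(\tau x)$ onto $Z(x)$, and both sets have $k$ points. Since $U$ is connected, there is a permutation $i\mapsto i'$ with $S^n\circ\psi_i\circ\tau=\psi_{i'}$ on $U$. Hence $A_i\cap\tau U=\tau A_{i'}$ mod $0$. By (\ref{distortion}),
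$$\mu(A_i\cap\tau U)\geq c\,\mu(\tau U)\quad\text{for }1\leq i\leq k,$$
with $c>0$ independent of $n$ and $\tau$.

Suppose $k\geq2$. Fix a ball $U'$ with closure in $U$, and let $\varphi$ be any continuous function on $M$. For large $n$, $\varphi$ oscillates by at most $1/2$ on each $\tau U$. So $|\varphi-1_{A_1}|\geq1/4$ holds on all of $A_1\cap\tau U$ or on all of $A_2\cap\tau U$. For large $n$, every component of $f^{-n}U$ which meets $U'$ lies in $U$. Summing over $\tau$ and using mixing,
$$\|\varphi-1_{A_1}\|_{L^1}\geq\frac c4\lim_{n\to\infty}\mu(U'\cap f^{-n}U)=\frac c4\mu(U')\mu(U).$$
This contradicts the density of continuous functions in $L^1$. \qed

\section{Splitting off a Bernoulli shift}
We now turn to the direction along the leaves.

\begin{prop}\label{split}
$(f,\mu)$ is isomorphic to $(\bar f,\bar\mu)\times\mathcal B_d$, where $d=d_f$.
\end{prop}

By Lemma \ref{degree}(c) we may assume $d\geq2$. Section \ref{labels} introduces a family of labelings of the preimages. Section \ref{sync} shows that one of them generates. The argument combines a synchronizing word, as in \cite{AMT}, with coupling from the past \cite{PW}.

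\subsection{Labeling the preimages}\label{labels}
We first find a Borel section $s\colon B\to M$ of $\pi$ with $f\circ s=s\circ\bar f$. Start with any Borel section $s_0$. Let $s_{n+1}(b)$ be a preimage in $M_b$ of $s_n(\bar fb)$ which is nearest to $s_n(b)$. Here and below, ties are broken by a fixed Borel order on $M$. By (\ref{lift}), $\dist(s_{n+1}(b),s_n(b))\leq\lambda^nD$. Put $s=\lim s_n$.

Fix a smooth $1$-Lipschitz embedding $\iota\colon M\to\mathbb R^l$. Fix $\eta\in(0,1)$ with $\lambda_1:=\lambda\frac{1+\eta}{1-\eta}<1$. For $t\in\mathbb R^l$ with $|t|\leq\eta$, and $x\in M_b$, put
$$u_t(x)=\dist(x,s(b))+\langle t,\iota(x)-\iota(s(b))\rangle.$$
This function is $2$-Lipschitz on each leaf, and lies between $(1\pm\eta)\dist(x,s(b))$. For $y\in M_{\bar fb}$, list its preimages in $M_b$ as $\tau_{b,1}y,\dots,\tau_{b,d}y$, in nondecreasing order of $u_t$. By (\ref{lift}), one of them is within $\lambda\dist(y,s(\bar fb))$ of $s(b)$. Therefore
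\begin{equation}\label{steer}
\dist(\tau_{b,1}y,s(b))\leq\lambda_1\dist(y,s(\bar fb)).
\end{equation}

For $x\in M_b$, let $\Delta_t(x)$ be the least gap between the values of $u_t$ at the $d$ points of $M_b\cap f^{-1}(fx)$. The bijection in (\ref{lift}) changes each value by at most $2\lambda\dist(y,y')$. So it preserves the order if the gaps exceed twice this amount:
\begin{equation}\label{stable}
\Delta_t(\tau_{b,a}y)>4\lambda\dist(y,y')\ \Longrightarrow\ \dist(\tau_{b,a}y,\tau_{b,a}y')\leq\lambda\dist(y,y').
\end{equation}
The $\iota$-images of distinct preimages of a point are uniformly separated. Hence, if $t$ is uniformly distributed in the ball $|t|\leq\eta$, there is $C$ such that
\begin{equation}\label{gap}
\operatorname{Prob}\{t\colon\Delta_t(x)\leq\varepsilon\}\leq C\varepsilon\quad\text{for all }x\in\pi^{-1}B,\ \varepsilon>0.
\end{equation}

\subsection{Synchronization}\label{sync}
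Let $(W,\mathbb P,\sigma)$ be the system $(B,\bar\mu,\bar f)\times\mathcal B_d$, with points $\omega=(b,a_0,a_1,\dots)$. It is mixing. Give $x\in M_b$ the label $a$ if $x=\tau_{b,a}(fx)$. Let $\Theta(x)\in W$ consist of $b$ and the labels of $x,fx,\dots$. Then $\Theta\circ f=\sigma\circ\Theta$, and iterating Lemma \ref{degree}(b) gives $\Theta_*\mu=\mathbb P$. We choose $t$ so that $\Theta$ is injective mod $0$.

Put
$$z_n(\omega)=\tau_{b,a_0}\circ\cdots\circ\tau_{\bar f^{n-1}b,a_{n-1}}(s(\bar f^nb)).$$
Given $b$, this point is uniform among the $d^n$ preimages of $s(\bar f^nb)$ in $M_b$. So its law $\nu_n$ does not depend on $t$. By (\ref{gap}) and Fubini's theorem, we can fix $\varepsilon>0$ and $t$ such that
$$\sum_{j\geq1}\nu_j\{\Delta_t\leq4\varepsilon\lambda^j\}\leq\frac12.$$
Fix $k$ with $\lambda_1^kD\leq\varepsilon$. Let $W_n$ be the event that
$$\Delta_t(z_j(\sigma^{n-j}\omega))>4\varepsilon\lambda^j\ \ (1\leq j\leq n),\quad\text{and}\quad a_n=\dots=a_{n+k-1}=1.$$
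The first condition involves only $b,a_0,\dots,a_{n-1}$. Hence $\mathbb P(W_n)\geq d^{-k}/2$, and $\limsup W_n$ has positive measure.

Let $\Theta(x)=\omega\in W_n$. By (\ref{steer}), $\dist(f^nx,s(\bar f^nb))\leq\varepsilon$. Applying (\ref{stable}) $n$ times gives $\dist(x,z_n(\omega))\leq\varepsilon\lambda^n$. So $\Theta^{-1}(\omega)$ has at most one point for $\omega\in\limsup W_n$.

The set of all $\omega$ with this property has analytic complement, and so is measurable. It is invariant, since $\tau_{b,a_0}$ maps $\Theta^{-1}(\sigma\omega)$ bijectively onto $\Theta^{-1}(\omega)$. By ergodicity it has full measure. This proves Proposition \ref{split}. \qed

\subsection{Proof of Theorem A}
Part (1) is Proposition \ref{split}. For (2), apply Proposition \ref{rigid} to $h$ and to $h^{-1}$. The two resulting maps are mutually inverse and intertwine the cores almost everywhere, and hence everywhere by continuity.

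The necessity in (3) follows from (2) and (\ref{trees}). Conversely, let $\bar h$ be a $C^r$ conjugacy of the cores. It lifts locally to $C^1$ maps from $V_f$ to $V_g$, and the images of countably many such lifts cover $V_g$. The same holds for $\bar h^{-1}$. So $\dim V_f=\dim V_g$, and $\bar h$, $\bar h^{-1}$ preserve null sets. By ergodicity, $\bar h_*\bar\mu_f=\bar\mu_g$. By (1), the number of preimages under $f$ is $d_f$ times the a.e.\ number under $\bar f$, and likewise for $g$. Hence $d_f=d_g$, and (1) shows that $f$ and $g$ are isomorphic. \qed

\begin{proof}[Proof of the Corollary]
By Lemma \ref{degree}(d), the hypothesis forces $E=0$, so $d_f=1$. If $g$ is isomorphic to $f$, then $d_g=1$ as above, and the leaves of $g$ are points too. Now apply Theorem A(2). The condition is open because periodic points persist. It is dense because a small perturbation near $x$ multiplies $D_xf^n$ by any scalar close to $1$.
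\end{proof}

\section{Triangular maps}
Let $\Omega=\{0,1\}^{\mathbb N}$, $\mathbb N=\{1,2,\dots\}$, with addition mod $2$, unit vectors $e_k$, and the uniform product measure $m$. The {\it tail class} of a sequence consists of those which differ from it in finitely many places.

Fix a nondecreasing sequence of integers $n_k\geq k$. A map $\Psi\colon\Omega\to\Omega$ is {\it triangular with range} $(n_k)$ if it has the form
$$\Psi(v)_k=v_k+\psi_k(v_{k+1},\dots,v_{n_k}).$$
We topologize these maps by the product topology on $(\psi_k)_k$. Similarly, a map of $\{0,1\}^K$ is triangular if it adds to each coordinate a function of the later ones. Such a map is a bijection.

Solving for the coordinates in decreasing order shows that $\Psi$ preserves $m$ and maps each tail class bijectively onto a tail class. Let $s_kv$ be the point in the tail class of $v$ such that
$$\Psi(s_kv)=\Psi(v)+e_k.$$
The $s_k$ are commuting continuous involutions which preserve $m$. The map $s_k$ flips the $k$-th coordinate and fixes all later ones. For $n\geq n_k$, the first $n$ coordinates of $s_kv$ depend only on those of $v$ and on $\psi_1,\dots,\psi_k$.

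\begin{definition}
{\rm We write $\Psi\sim\Psi'$ if there is an automorphism $\theta$ of $(\Omega,m)$ such that $\Psi'\circ\theta=\Psi$ and $\theta\circ s_k=s_k'\circ\theta$ a.e., for every $k$.}
\end{definition}

\begin{prop}\label{encode}
There exist a sequence $(n_k)$ and a Borel map $T\mapsto\Psi_T$, from $\Aut$ to the triangular maps with range $(n_k)$, such that $\Psi_T\sim\Psi_{T'}$ if and only if $T$ and $T'$ are isomorphic.
\end{prop}

Section \ref{skew} defines a skew product, and Section \ref{recover} shows that it remembers $T$. Section \ref{coding} puts it in triangular form. The construction depends on a coupling lemma, in the spirit of Vershik's standardness criterion \cite{V}, whose proof is deferred to Section \ref{proofcouple}.

\subsection{A skew product}\label{skew}
A permutation $h$ acts on sequences by $(ha)_i=a_{h^{-1}i}$.

\begin{lemma}\label{couple}
Let $A$ be a finite set, $N_0\geq1$ and $\varepsilon>0$. There exist $N>N_0$ and a list $h_1,\dots,h_K$, containing every element of the symmetric group $S_N$, with the following properties. Put $\Pi(v)=h_1^{v_1}\cdots h_K^{v_K}$, and let $v$ be uniform in $\{0,1\}^K$.
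\smallskip

\noindent{\rm (a)} The law of $\Pi(v)$ is within $\varepsilon$ of uniform on $S_N$, in total variation.

\noindent{\rm (b)} For each probability $\nu$ on $A$ there are a word $a^*\in A^N$ and triangular maps $\Lambda_a$ of $\{0,1\}^K$, $a\in A^N$, all Borel in $\nu$, as follows. If $a$ has law $\nu^N$ and is independent of $v$, then $\Pi(\Lambda_av)a$ and $\Pi(v)a^*$ have the same first $N_0$ letters with probability at least $1-\varepsilon$.
\end{lemma}

Let $G=\langle t\rangle\times\bigcup_NS_N$, where $t$ has infinite order. Put $A_j=\{1,\dots,2^j\}^{j+1}$ and $N_0=1$. Apply the lemma successively to $(A_j,N_{j-1},2^{-j})$. This gives $N_j$, a list of length $K_j$, and its product map $\Pi_j$. Put
$$k_0=0,\qquad k_j=k_{j-1}+1+K_j,\qquad I_j=(k_{j-1},k_j].$$
Let $(g_k)_{k\in I_j}$ consist of $t$ followed by the $j$-th list. Set $n_k=k_{j+1}$ for $k\in I_j$. None of this depends on $T$.

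Given $T\in\Aut$, let $G$ act on $Y=[0,1]^{\mathbb N}$, with product Lebesgue measure, where $t$ applies $T$ to every coordinate. For $(\omega,y)\in\Omega\times Y$ put
$$\gamma_k(\omega)=g_1^{\omega_1}\cdots g_k^{\omega_k},\qquad y^k=\gamma_k(\omega)^{-1}y.$$
Under the product measure, each $y^k$ has the law of $y$ and is independent of $\omega$. Let $\tilde s_k$ be the map of $\Omega\times Y$ which flips $\omega_k$ and keeps $y^k$ fixed. It preserves the measure, and fixes $y^n$ for all $n\geq k$. Define $\tilde s_k'$ in the same way from $T'$.

\subsection{Recovering the automorphism}\label{recover}
\begin{lemma}\label{remember}
$T$ and $T'$ are isomorphic if and only if some automorphism of $\Omega\times Y$ fixes $\omega$ and conjugates every $\tilde s_k$ to $\tilde s_k'$.
\end{lemma}

\begin{proof}
If $ST=T'S$, apply $S$ to every coordinate of $y$.

Conversely, write the automorphism as $(\omega,y)\mapsto(\omega,\theta_\omega y)$, where $\theta_\omega$ is an automorphism of $Y$. For a.e.\ $\omega$, and every $\omega'$ which agrees with $\omega$ beyond $k$,
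\begin{equation}\label{cocycle}
\theta_{\omega'}\circ c_T=c_{T'}\circ\theta_\omega,\qquad c=\gamma_k(\omega')\gamma_k(\omega)^{-1}.
\end{equation}
Here the subscripts indicate the two actions of $G$. Taking the pairs with $c=1$, we see that $\theta_\omega$ is a function of $(\gamma_k,\omega_{k+1},\omega_{k+2},\dots)$, for every $k$.

Fix $n$, and write $\gamma_{k_j}=\gamma_n\delta_j$ for large $j$. The element $\delta_j$ depends only on $\omega_{n+1},\dots,\omega_{k_j}$, and its two components are independent. The exponent of $t$ is binomial, with a number of trials tending to infinity. The permutation is within $2^{-j}$ of uniform on $S_{N_j}$, by Lemma \ref{couple}(a). So left translation by a fixed element of $G$ changes the law of $\delta_j$ by $o(1)$ in total variation. It follows that the conditional law of $\theta_\omega$ given $\omega_1,\dots,\omega_n$ does not depend on these bits. As $n$ is arbitrary, $\theta_\omega$ is a.e.\ equal to a constant $\theta$.

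Take $\omega_1=\dots=\omega_k=0$ and $\omega'=\omega+e_k$ in (\ref{cocycle}). Then $c=g_k$, so $\theta$ intertwines the two actions of $G$. The first coordinate of $\theta y$ is thus invariant under finite permutations of $y_2,y_3,\dots$. By the Hewitt--Savage law it equals $S(y_1)$ for some measure-preserving $S$. By symmetry, $\theta$ applies $S$ to every coordinate. The same argument for $\theta^{-1}$ shows that $S$ is invertible. The action of $t$ gives $ST=T'S$.
\end{proof}

\subsection{Triangular coordinates}\label{coding}
For $x\in[0,1]$, let $Q_j(x)\in A_j$ record the dyadic intervals of length $2^{-j}$ which contain $x,Tx,\dots,T^jx$. Put
$$a^j=\big(Q_j(y_i^{k_j})\big)_{1\leq i\leq N_j}.$$
This word has independent, identically distributed letters, and it is independent of $\omega$. We have $\gamma_{k_j}=t^ih$ with $0\leq i\leq j$ and $h\in S_{N_j}$. So $\omega$ and $a^j$ determine $y_1,\dots,y_{N_j}$ to within $2^{-j}$.

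Apply Lemma \ref{couple}(b) to the law of $Q_j$, obtaining $a_j^*$ and maps $\Lambda^j_a$. Regard $\Lambda_a^j$ as a map of $\{0,1\}^{I_j}$ which fixes the first bit, and let $\Pi_j$ ignore that bit. Define $w=w(\omega,y)\in\Omega$ by
$$\omega|I_j=\Lambda^j_{a^j}(w|I_j)\quad\text{for all }j.$$
Then $w|I_j$ is uniform and independent of $a^j$. Observe that
$$y^{k_j}=t^{\omega_{k_j+1}}\,\Pi_{j+1}(\omega|I_{j+1})\,y^{k_{j+1}},$$
and that $Q_{j+1}(x)$ determines both $Q_j(x)$ and $Q_j(Tx)$. Hence $a^j$ is computed by a fixed rule from $\omega_{k_j+1}=w_{k_j+1}$ and the first $N_j$ letters of $\Pi_{j+1}(\omega|I_{j+1})a^{j+1}$. Apply the same rule to $\Pi_{j+1}(w|I_{j+1})a_{j+1}^*$, and call the result $F_j(w|I_{j+1})$. By Lemma \ref{couple}(b) and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{guess}
a^j=F_j(w|I_{j+1})\quad\text{for all large }j.
\end{equation}

Define $\Psi=\Psi_T$ by
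$$\Psi(v)|I_j=\Lambda^j_{F_j(v|I_{j+1})}(v|I_j).$$
It is triangular with range $(n_k)$. It depends on $T$ only through the laws of the $Q_j$, and so is Borel in $T$. By (\ref{guess}), $\Psi(w)$ lies in the tail class of $\omega$. Let $\Xi(\omega,y)$ be the unique $v$ in the tail class of $w$ with $\Psi(v)=\omega$.

The map $\Xi$ is injective mod $0$. Indeed, $v$ determines $\omega$, and by (\ref{guess}) it determines the sequence $(a^j)$ up to finitely many terms. This determines $y$. Since $\tilde s_k$ changes only finitely many coordinates of $w$, we have $\Xi\circ\tilde s_k=s_k\circ\Xi$. So the law of $\Xi$ is invariant under all $s_k$. The group generated by $s_1,\dots,s_n$ acts simply transitively on the points with given coordinates beyond $n$. Therefore this law is $m$.

Thus $\Xi$ is an isomorphism which carries the coordinate $\omega$ to $\Psi$, and $\tilde s_k$ to $s_k$. Proposition \ref{encode} now follows from Lemma \ref{remember}. \qed

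\subsection{Proof of Lemma \ref{couple}}\label{proofcouple}
Choose $N>N_0$ with $N_0\sqrt{|A|/N}\leq\varepsilon/3$. Let $h_1,\dots,h_K$ be an enumeration of $S_N$ repeated $L$ times. The random product over one enumeration gives positive mass to every permutation. So the law of $\Pi(v)$ tends to uniform as $L\to\infty$. Choose $L$ so that its distance from uniform and $(1-2^{-N!})^L$ are both at most $\varepsilon/3$. This gives (a).

Let $\#_c(a)$ be the number of occurrences of the letter $c$ in $a$. The least Hamming distance from $a^*$ to a rearrangement of $a$ is $\frac12\sum_c|\#_c(a)-\#_c(a^*)|$. If $a$ and $a^*$ are independent with law $\nu^N$, its expectation is at most
$$\frac12\sum_{c\in A}\sqrt{2N\nu(c)}\leq\sqrt{|A|N}.$$
Let $a^*$ be the first word for which the expectation over $a$ satisfies this bound. For each $a$, let $\rho_a$ be the first permutation such that $\rho_a^{-1}a$ realizes the least distance.

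Define $\omega=\Lambda_av$ as follows. Start with $\xi_K=\rho_a$ and $\zeta_K=1$. For $k=K,\dots,1$, put $\omega_k=v_k+1$ if $h_k\xi_k=\zeta_k\neq\xi_k$, and $\omega_k=v_k$ otherwise. Then put
$$\xi_{k-1}=h_k^{\omega_k}\xi_k,\qquad\zeta_{k-1}=h_k^{v_k}\zeta_k.$$
The map $\Lambda_a$ is triangular. Once $\xi$ and $\zeta$ agree, they continue to agree. If $v$ vanishes throughout one enumeration, then they stay put until $h_k=\zeta_k\xi_k^{-1}$, and merge at that step. So $\Pi(\omega)\rho_a=\Pi(v)$ with probability at least $1-\varepsilon/3$.

On this event, $\Pi(\omega)a=\Pi(v)\rho_a^{-1}a$. The probability that $\Pi(v)$ moves a disagreement between $\rho_a^{-1}a$ and $a^*$ into the first $N_0$ places is at most $N_0\sqrt{|A|/N}+\varepsilon/3$. Adding the errors proves (b). \qed

\section{Realization on the circle}
Fix $\alpha\in(0,1)$, a range $(n_k)$, and an integer $d\geq5$ such that
\begin{equation}\label{d}
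\frac{\log(d-2)}{\log(2d)}\geq\alpha.
\end{equation}

\begin{prop}\label{realize}
There is a map $\Psi\mapsto f_\Psi$ from the triangular maps with range $(n_k)$ to $\mathcal E_d^\alpha$, continuous for the $C^1$ topology, such that $f_\Psi$ and $f_{\Psi'}$ are isomorphic if and only if $\Psi\sim\Psi'$.
\end{prop}

Section \ref{comb} turns $\Psi$ into a code on digit sequences. Section \ref{jac} builds a Jacobian which displays the output of this code. The isomorphisms are determined in Sections \ref{model} and \ref{isoms}.

\subsection{A hidden state}\label{comb}
Let $\Sigma$ be the space of sequences $x=x_0x_1\cdots$ of digits $0,\dots,d-1$, with the shift $\sigma$. The digits $1$ and $2$ are {\it special}, and carry the {\it bits} $0$ and $1$ respectively. The others are {\it ordinary}. The {\it skeleton} of a sequence or word is obtained by replacing each special digit by $*$.

A special position has {\it level} $k$ if the number of ordinary digits between it and the next special position lies in $[(k-1)^2,k^2)$. Call $x$ {\it ordered} if every level occurs, and the first occurrences of the levels $1,2,\dots$ come in this order. Let $\Sigma_0$ be the set of $x$ such that $\sigma^ix$ is ordered for infinitely many $i$. It satisfies $\sigma^{-1}\Sigma_0=\Sigma_0$, and it meets every cylinder.

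\begin{lemma}\label{full}
If the positions are special independently with probability $2/d$, then $x\in\Sigma_0$ almost surely.
\end{lemma}

\begin{proof}
The successive levels are independent. Given that a level is at least $k$, it equals $k$ with probability $1-(1-2/d)^{2k-1}$. The product of these numbers is positive, and is the probability of being ordered. The ergodic theorem finishes the proof.
\end{proof}

Let $x\in\Sigma_0$. We look for {\it states} $\xi_i\in\Omega$, $i\geq0$, such that:
\smallskip

\noindent(S1) if $x_i$ is ordinary, then $\xi_i=\xi_{i+1}$;

\noindent(S2) if $i$ has level $k$, then $\xi_i$ is whichever of $\xi_{i+1}$, $s_k\xi_{i+1}$ has $k$-th coordinate equal to the bit of $x_i$.
\smallskip

A solution exists by compactness. Recall that $s_j$ does not change the $k$-th coordinate for $j<k$. So if $\sigma^ix$ is ordered, then $(\xi_i)_k$ is the bit at the first position $\geq i$ of level $k$. Since each state determines the earlier ones, the solution is unique.

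Let $L_\Psi x\in\Sigma_0$ have the same skeleton as $x$, with the bit $\Psi(\xi_i)_k$ at each position $i$ of level $k$. Note that $L_{\rm id}$ is the identity. For $z\in\Sigma_0$, let $\omega(z)\in\Omega$ list the bits at the first occurrences of the levels $1,2,\dots$. Put
$$X_\Psi=\{(z,v)\in\Sigma_0\times\Omega\colon\Psi(v)=\omega(z)\}.$$
For $(z,v)\in X_\Psi$, let $v^i$ be the point in the tail class of $v$ with $\Psi(v^i)=\omega(\sigma^iz)$. Define $\sigma_\Psi(z,v)=(\sigma z,v^1)$.

\begin{lemma}\label{bij}
The map $x\mapsto(L_\Psi x,\xi_0)$ is a Borel bijection from $\Sigma_0$ to $X_\Psi$ which conjugates $\sigma$ to $\sigma_\Psi$.
\end{lemma}

\begin{proof}
The points $\Psi(\xi_i)$ and $\Psi(\xi_{i+1})$ can differ only in the coordinate given by the level of $i$. Hence $\Psi(\xi_i)=\omega(\sigma^iL_\Psi x)$. So the map takes values in $X_\Psi$, and $v^i=\xi_i$. Conversely, given $(z,v)$, let $x$ have the skeleton of $z$ and the bit $(v^i)_k$ at each position $i$ of level $k$. Then $(v^i)$ solves (S1), (S2) for $x$, and $L_\Psi x=z$. This is the inverse map.
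\end{proof}

Consider a word of length $R$ which begins with a special digit and contains at least two special digits. Call it {\it decisive} if the following holds for all $\Psi$ with the given range. Among the $x\in\Sigma_0$ whose skeleton begins with that of the word, the first bit of $L_\Psi x$ is determined by $x_0,\dots,x_{R-1}$ and a fixed finite set of the $\psi_k$. This property depends only on the skeleton of the word.

\begin{lemma}\label{decisive}
Every $x\in\Sigma_0$ with $x_0$ special has a decisive prefix.
\end{lemma}

\begin{proof}
Choose $i\geq1$ with $\sigma^ix$ ordered. Let $K$ bound the levels before $i$, and put $n=n_K$. Take the prefix which ends at the special position following the first position $\geq i$ of level $n$. For every sequence in $\Sigma_0$ with this initial skeleton, the first $n$ coordinates of $\xi_i$ are bits of the prefix. The maps $s_1,\dots,s_K$ act on these coordinates independently of the others. So the prefix and $\psi_1,\dots,\psi_K$ determine the first $n$ coordinates of $\xi_0$, and hence $\Psi(\xi_0)_k$ for every $k\leq K$.
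\end{proof}

Let $\mathcal W$ be the set of decisive words with no shorter decisive prefix. For $w\in\mathcal W$, let $\ell_\Psi(w)$ be the first bit of $L_\Psi x$ for $x\in\Sigma_0$ in the cylinder $[w]$. Changing the first bit of $w$ changes $\ell_\Psi(w)$, by (S2). If the first position of $w$ has level $k$, then $|w|\geq(k-1)^2+2\geq k$.

\subsection{The Jacobian}\label{jac}
Identify digit sequences with base $d$ expansions. Let $C$ be the distribution function of a number whose digits are independent and uniform among the ordinary digits. It is H\"older with exponent $\kappa=\log(d-2)/\log d$. For each ordinary word $w$, it is constant on the interval $[w1]\cup[w2]$, with value in $(0,1)$. Put $b=C(1-C)$. This function depends only on the skeleton, is positive on $\Sigma_0$, and vanishes at $0$ and $1$. Define
$$E_\Psi(x)=\sum_{w\in\mathcal W}(-1)^{\ell_\Psi(w)}\,d^{-2|w|}\,1_{[w]}(x)\,b(\sigma^{|w|}x).$$
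Each term vanishes at the endpoints of $[w]$. So the terms with $|w|=n$ add up to a function on the circle of $\kappa$-H\"older norm $O(d^{(\kappa-2)n})$. Hence $E_\Psi$ is $\kappa$-H\"older on the circle, and depends continuously on $\Psi$. Also $|E_\Psi|<1$ and $E_\Psi(1x)=-E_\Psi(2x)$.

Put $c_1=c_2=0$. For the ordinary digits $a$, choose distinct nonzero integers $c_a$ with sum zero. Let $\eta=d^{-1}(1+\max|c_a|)^{-1}$, and define
$$p_\Psi(ax)=\frac1d+\eta\,b(x)\big(c_a+E_\Psi(ax)\big).$$
This function is $\kappa$-H\"older on the circle. It satisfies $|p_\Psi-1/d|\leq1/(4d)$ and
$$\sum_ap_\Psi(ax)=1,\qquad p_\Psi(1x)+p_\Psi(2x)=\frac2d.$$
Write $p=p_{\rm id}$. On $\Sigma_0$, the modulus $|E_\Psi|$ depends only on the skeleton and not on $\Psi$. By Lemma \ref{decisive}, it is positive exactly when the first digit is special. Therefore:
\smallskip

\noindent(J1) $p_\Psi=p\circ L_\Psi$ on $\Sigma_0$;

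\noindent(J2) for $z\in\Sigma_0$, the $d$ numbers $p(az)$ are distinct and depend only on the skeleton of $z$. Their order does not depend on $z$.
\smallskip

We use the following theorem \cite{W}. If $P$ is positive and H\"older on $\Sigma$ and $\sum_aP(ax)=1$, then there is a unique $\sigma$-invariant probability under which $P(x)$ is the conditional probability of $x$ given $\sigma x$. This measure has trivial tail. Let $\nu_\Psi$ be the measure for $P=p_\Psi$, and write $\nu=\nu_{\rm id}$. By Lemma \ref{full}, $\nu_\Psi(\Sigma_0)=1$.

We pass to a circle map in the usual way (cf.\ \cite{Q}). Let $H(x)=\nu_\Psi([0,x])$, and let $f_\Psi$ be the conjugate by $H$ of multiplication by $d$. Then $f_\Psi$ preserves Lebesgue measure, is isomorphic to $(\sigma,\nu_\Psi)$, and has derivative $1/(p_\Psi\circ H^{-1})>1$. Every cylinder of length $n$ has measure at least $(2d)^{-n}$. So $H^{-1}$ is H\"older with exponent $\log d/\log(2d)$, and (\ref{d}) gives $f_\Psi\in\mathcal E_d^\alpha$. By uniqueness, $\nu_\Psi$ depends weakly continuously on $\Psi$. Hence $H$ and $H^{-1}$ vary continuously in the uniform norm, and $f_\Psi$ in the $C^1$ norm.

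\subsection{A relative product}\label{model}
By (J2), under $\nu$ the bits are independent given the skeleton. A bit of level $k$ takes each value with a probability within $d^{-2k}$ of $1/2$. So the conditional law of $\omega(z)$ has a density with respect to $m$ which is bounded above and away from zero.

For $\omega\in\Omega$, let $z^\omega$ be obtained from $z$ by writing $\omega_k$ as the bit at the first occurrence of level $k$, for every $k$. We conclude that:
\smallskip

\noindent(J3) the law of $\omega(z)$ under $\nu$ is equivalent to $m$, and the law of $z^\omega$ under $\nu\times m$ is equivalent to $\nu$.
\smallskip

Let $m=\int m_\omega\,dm(\omega)$ be the disintegration along the fibers of $\Psi$. Then $(s_k)_*m_\omega=m_{\omega+e_k}$ for a.e.\ $\omega$. By (J3),
$$\hat\nu_\Psi=\int\delta_z\times m_{\omega(z)}\,d\nu(z)$$
is a well-defined measure on $X_\Psi$.

\begin{lemma}\label{measure}
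The bijection in Lemma \ref{bij} carries $\nu_\Psi$ to $\hat\nu_\Psi$.
\end{lemma}

\begin{proof}
Under $\hat\nu_\Psi$, the conditional law of $v^1$ given $z$ is $m_{\omega(\sigma z)}$, which depends only on $\sigma z$. Hence $\hat\nu_\Psi$ is $\sigma_\Psi$-invariant, and the conditional probability of $(z,v)$ given its image is $p(z)$. By (J1), the corresponding measure on $\Sigma_0$ has conditional probabilities $p_\Psi$. By uniqueness it is $\nu_\Psi$.
\end{proof}

\subsection{Proof of Proposition \ref{realize}}\label{isoms}
By Lemma \ref{measure}, we may replace $f_\Psi$ by $(\sigma_\Psi,\hat\nu_\Psi)$. If $\theta$ realizes $\Psi\sim\Psi'$, then $(z,v)\mapsto(z,\theta v)$ is an isomorphism.

Conversely, let $h$ be an isomorphism from $\sigma_\Psi$ to $\sigma_{\Psi'}$. It preserves the conditional probabilities of preimages. By (J2), the digit $z_0$ is determined by the rank of $p(z)$ among these probabilities. So $h$ preserves $z_0$, and hence all of $z$. We can write
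$$h(z,v)=(z,\theta_zv),$$
where $\theta_z$ is an isomorphism from $(\Omega,m_{\omega(z)})$ to $(\Omega,m'_{\omega(z)})$. We identify $\theta_z$ with its graph measure on $\Omega\times\Omega$, so that it takes values in a standard Borel space.

The map $v\mapsto v^i$ depends only on $\omega(z)$ and $\omega(\sigma^iz)$, and $h$ commutes with the dynamics. Hence there is a Borel set $\Sigma_1\subset\Sigma_0$ of full measure, a union of tail classes, such that for $z,z'\in\Sigma_1$ in the same tail class,
\begin{align}
\theta_{z'}&=\theta_z&&\text{if }\omega(z')=\omega(z),\label{same}\\
\theta_{z'}\circ s_k&=s_k'\circ\theta_z&&\text{if }\omega(z')=\omega(z)+e_k.\label{flip}
\end{align}
Give $\theta_z$ a fixed value outside $\Sigma_1$.

If $z,z'\in\Sigma_0$ are in the same tail class, then all large levels first occur at the same positions in both. So $z^\omega$ and $(z')^\omega$ are in the same tail class. By (\ref{same}), $z\mapsto\theta_{z^\omega}$ is a tail function for every $\omega$. It is therefore $\nu$-a.e.\ equal to a constant $\bar\theta_\omega$, which is measurable in $\omega$ by Fubini's theorem. By (J3), $\theta_z=\bar\theta_{\omega(z)}$ for $\nu$-a.e.\ $z$.

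The maps $\bar\theta_\omega$ combine to an automorphism $\theta$ of $(\Omega,m)$ with $\Psi'\circ\theta=\Psi$. Finally, let $z'$ be obtained from $z$ by flipping the first bit of level $k$. This operation preserves null sets. So (\ref{flip}) and (J3) give $\theta\circ s_k=s_k'\circ\theta$ a.e. Hence $\Psi\sim\Psi'$. \qed

\subsection{Proof of Theorem B}
Take $(n_k)$ and $\Psi_T$ from Proposition \ref{encode}. For any $d\geq5$ satisfying (\ref{d}), put $f_T=f_{\Psi_T}$. This map is Borel in $T$. By Propositions \ref{realize} and \ref{encode}, $f_T$ and $f_{T'}$ are isomorphic exactly when $T$ and $T'$ are. \qed

\end{document}
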